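\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Fill}{\operatorname{fill}}

\title{A hereditarily indecomposable Julia set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a transcendental entire function $f$ for which $J(f)\cup\{\infty\}$ is a hereditarily indecomposable continuum. This answers, for entire functions and in its hereditary form, the question of Mayer and Rogers whether a Julia set can be indecomposable. In earlier examples, such continua appeared only as proper subsets of the Julia set. Our function can be chosen to have lower order zero.
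\end{abstract}

\maketitle

\section{Introduction}

The Julia set $J(f)$ of a rational or entire function $f$ consists of the points near which the iterates of $f$ fail to be normal. A basic problem of complex dynamics is to decide which topological spaces arise in this way. When $f$ is transcendental, $J(f)$ is closed and unbounded, and the natural object to study is $\hat J(f):=J(f)\cup\{\infty\}$.

\begin{defn}
A continuum (a non-empty compact connected metric space) is \emph{indecomposable} if it is not the union of two proper subcontinua. It is \emph{hereditarily indecomposable} if all its subcontinua are indecomposable; equivalently, if any two subcontinua that intersect are nested.
\end{defn}

In 1993, Mayer and Rogers \cite{MR} asked whether the Julia set of a polynomial can be indecomposable. To our knowledge this is still open, for rational maps as well; see \cite[Question~12]{CM}. The question matters because any rational counterexample to Makienko's conjecture would have such a Julia set. This was proved in \cite{CMMR}, where it is also noted that no indecomposable Julia set was known.

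For entire functions, many indecomposable continua have been found \emph{inside} Julia sets, beginning with Devaney's work on the exponential map \cite{Dev}. The result closest to ours is due to Rempe \cite{Re}, with a more direct proof by Benitez and Rempe \cite{BR}. It concerns the pseudo-arc, the best-known hereditarily indecomposable continuum.

\begin{thm}[\cite{Re,BR}]
There is a transcendental entire function $f$ such that $\hat J(f)$ is an uncountable union of pseudo-arcs, any two of which meet only at $\infty$.
\end{thm}

More recently, Mart\'i-Pete, Rempe and Waterman \cite{MRW} showed that the boundary of any full compact set lies in the Julia set of some entire function. This applies, for example, to pseudo-arcs and to Lakes of Wada continua. In these results the wild continuum is only a small part of the Julia set; in a bouquet of pseudo-arcs, $\infty$ is even a cut point. We show that it can be the whole.

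\begin{thm}[A hereditarily indecomposable Julia set]\label{thm:main}
There is a transcendental entire function $f$ such that $\hat J(f)$ is a hereditarily indecomposable continuum.
\end{thm}

\begin{thm}[Growth and Fatou set]\label{thm:growth}
The function in Theorem~\ref{thm:main} can be chosen so that every point of its Fatou set escapes to infinity, and so that
\[ \log M(r,f)\le(\log r)^6 \]
for a sequence of radii $r\to\infty$, where $M(r,f)=\max_{|z|=r}|f(z)|$. In particular, $f$ has lower order zero.
\end{thm}

\begin{cor}\label{cor:nested}
For this function, $J(f)$ is connected and contains no arc, and any two unbounded closed connected subsets of $J(f)$ are nested.
\end{cor}

\begin{rmk}
The last claim conflicts with a statement in the literature. Rippon and Stallard \cite{RS} state a dichotomy for the core $A_R(f)$ of the fast escaping set, for suitable $R$. If $f$ has no multiply connected Fatou components, it says that $A_R(f)\cap J(f)$ is either a spider's web or has uncountably many unbounded components. For our function, the second alternative is excluded by Corollary~\ref{cor:nested}. The first is excluded by indecomposability: a loop in $J(f)$, together with the part of $J(f)$ that it surrounds, would be a proper subcontinuum with interior.

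The conflict disappears if components are replaced by \emph{continuum components}, that is, maximal sets in which any two points are joined by a compact connected subset. Indeed, an indecomposable continuum with one point removed is connected, but has uncountably many of these. The natural way to separate points of $A_R(f)$ uses preimages of a curve to infinity in its complement, and an unbounded domain need not contain such a curve. A similar phenomenon lies behind the gap in Baker's argument on completely invariant domains \cite{RGS}. We have not traced this point through the proof in \cite{RS}, and nothing below relies on that paper.
\end{rmk}

Our starting point is the idea of \cite{BR}, which adapts work of Henderson \cite{He}. There, ``wiggles'' are inserted one after another, further and further from the origin. Each barely changes the function on the region already fixed, but its iterated preimages force crookedness in that region. In \cite{BR} this takes place in a strip, where real parts provide a linear order. We must treat the whole plane, where there is no such order and where preimages branch.

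We therefore replace the strip by a fundamental annulus of a polynomial with Cantor Julia set, and the wiggle by a chain of pseudo-circles joined by spirals. The preimages of these pseudo-circles are nested in a tree, which takes the place of the linear order. The main step is to choose the annulus so that one preimage of its boundary is a single Jordan curve passing close to every point whose fate is still undecided. The next polynomial then sends almost everything outside the pattern very far away, and the process repeats.

Building entire functions by successive approximation goes back to Eremenko and Lyubich \cite{EL}; our way of trapping open sets in the Fatou set is as in \cite{MRW}. High powers of lemniscate polynomials were used to shape Julia sets in \cite{LY}. It is a classical principle that hereditary indecomposability survives when a point is replaced by a hereditarily indecomposable continuum onto which everything nearby spirals. Lemma~\ref{lem:crooked} uses an approximate version of it.

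\subsection*{Structure of the paper}
Section~\ref{sec:top} contains the continuum theory that we need. Section~\ref{sec:models} introduces our polynomial models and shows how to pass from one polynomial to the next. We choose the fundamental annulus in Section~\ref{sec:curve}, and the pattern inside it in Section~\ref{sec:pattern}. The theorems are proved in Section~\ref{sec:proof}.

\subsection*{Notation}
Distances and diameters are spherical. A \emph{Jordan disc} is the closure of a Jordan domain in $\Ch$. If $X\subset\C$ is compact, then $\Fill(X)$ is the union of $X$ and its bounded complementary components, and $X$ \emph{surrounds} the points of these components. We use standard facts of polynomial dynamics \cite{Mi} without comment, as well as the following fact of plane topology.

Let $E$ be a Jordan disc in a domain $\Omega$, and let finitely many disjoint points and Jordan discs in $\Omega\setminus E$ be given. Then there is a Jordan disc $E'\subset\Omega$ with $E\subset\inte E'$ such that each given disc is interior or exterior to $E'$, and each given point is interior, exterior or on the boundary, as we please. (Join them to $E$ by disjoint arcs, and thicken.)

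\section{Preliminaries on continua}\label{sec:top}

\begin{defn}[Crooked sets]
A compact set $X\subset\Ch$ is \emph{$\eps$-crooked} if, whenever two continua in $X$ intersect, one lies in the closed $\eps$-neighbourhood of the other.
\end{defn}

This property passes to compact subsets. A continuum that is $\eps$-crooked for all $\eps>0$ is hereditarily indecomposable.

\begin{lem}[Stability of crookedness]\label{lem:stable}
If $X$ is $\eps$-crooked, then its closed $\delta$-neighbourhood is $2\eps$-crooked for all small $\delta>0$.
\end{lem}
\begin{proof}
Otherwise, take a pair of offending continua for each $\delta=1/n$ and pass to Hausdorff limits. We obtain two intersecting continua in $X$, each having a point at distance at least $2\eps$ from the other.
\end{proof}

Let $\A=(\R/\Z)\times(0,1)$, with universal cover $\R\times(0,1)$. The following continuum was constructed by Bing \cite{Bi}; property (b) is due to Bellamy and Lewis \cite{BL}.

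\begin{thm}[The pseudo-circle]\label{thm:pc}
There is a continuum $\Psi\subset\A$ with the following properties.
\begin{enumerate}
\item $\A\setminus\Psi$ has exactly two components, one at each end of $\A$, and $\Psi$ is the boundary of each.
\item Let $\hat\Psi\subset\R\times(0,1)$ be the preimage of $\Psi$. Its two-point compactification $\hat\Psi\cup\{\pm\infty\}$ is a hereditarily indecomposable continuum.
\end{enumerate}
\end{thm}

\begin{lem}[Finite covers]\label{lem:cover}
The preimage $\Psi'$ of $\Psi$ in any connected finite cover of $\A$ is a hereditarily indecomposable continuum with property (a).
\end{lem}
\begin{proof}
By (a), $\Psi$ is a decreasing intersection of essential closed annuli. Hence $\Psi'$ is connected, and (a) lifts. A proper subcontinuum of $\Psi'$ omits a point of the common boundary of the two sides. It is therefore disjoint from a simple curve joining the two ends of the annulus, and lifts homeomorphically to the universal cover. So two intersecting proper subcontinua lift to intersecting subcontinua of $\hat\Psi$, which are nested by (b).
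\end{proof}

\section{A family of polynomial models}\label{sec:models}

\begin{defn}[Models]
A \emph{model} is a triple $(P,\Delta,Y)$, where
\begin{enumerate}
\item $P$ is a polynomial of degree at least two whose critical points all escape to infinity;
\item $\Delta\subset\C$ is a Jordan disc whose interior contains the critical values of $P$ and the set $K:=P^{-1}(\Delta)$;
\item $Y$ is a non-empty finite union of disjoint Jordan discs in $\inte\Delta\setminus K$.
\end{enumerate}
A point is \emph{captured} if its orbit meets $\inte Y$. It is \emph{free} if it escapes and its orbit avoids $Y$.
\end{defn}

For a model, $K$ is a Jordan disc and $P(\partial K)=\partial\Delta$. All points outside $K$ escape, and $J(P)=\bigcap_jP^{-j}(\Delta)$ is a Cantor set. The compact sets $P^{-j}(Y)$, $j\ge0$, are pairwise disjoint, and lie in $\inte K$ for $j\ge1$.

\begin{lem}[Free or captured]\label{lem:dich}
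Every domain $D\subset\C$ either contains a free point, or satisfies $P^j(D)\subset\inte Y$ for some $j\ge0$.
\end{lem}
\begin{proof}
The sets $P^{-j}(Y)$ form a locally finite family in $\C\setminus J(P)$. If $D$ has no free point, they cover the connected set $D\setminus J(P)$, which therefore lies in one of them. So does $D$, and $P^j$ is an open map.
\end{proof}

We now construct a polynomial that is close to $P$ on $K$ and sends $Y$ extremely far away. Set
\[ z_N:=e^{\sqrt N},\qquad B:=\{z\colon|z-z_N|\le1\}. \]

\begin{prop}[The next polynomial]\label{prop:next}
Let $(P,\Delta,Y)$ be a model, and let $b_1,\dots,b_p$ be free points. There are integers $q\ge1$ and $t_1,\dots,t_p\ge0$, constants $0<\kappa<\Lambda$, and for all large $N$ a polynomial $P_N$ of degree $d=qN$, with the following properties. Here $G=\lim_n d^{-n}\log^+|P_N^n|$ is the Green's function of $P_N$.
\begin{enumerate}
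\item $P_N\to P$ uniformly near $K$, and $P_N-z_N\to0$ uniformly on $Y$.
\item $\bigl|G(z)-\log^+|z|\bigr|\le\Lambda$ for all $z\in\C$.
\item Every critical point of $P_N$ escapes, and $G\le\Lambda$ at each of them.
\item $\kappa\le d^{t_i}G\le\Lambda$ on a fixed neighbourhood of $b_i$.
\item For each fixed $k$, the map $P_N^k$ is injective on $B$ when $N$ is large.
\end{enumerate}
\end{prop}
\begin{proof}
For each $b_i$ and each critical point of $P$, take the first point of its orbit outside $K$. Let $\mathcal X$ be the finite set of those such points that are not in $Y$. Since $P(\partial K)$ is disjoint from $K\cup Y$, there are disjoint bounded open sets $U\supset K$ and $V\supset Y$ with
\begin{equation}\label{eq:UV}
\bigl(\mathcal X\cup P(\overline U\setminus\inte K)\bigr)\cap(\overline U\cup\overline V)=\emptyset.
\end{equation}
The complement of $K\cup Y$ is connected. So Hilbert's lemniscate theorem \cite[Theorem~5.5.8]{Ra} gives a polynomial $Q$, of degree $q$ say, with $|Q|<1$ on $K\cup Y$ and $|Q|>1$ off $U\cup V$. After multiplying $Q$ by a constant close to $1$, we find $\sigma>1$ such that
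\[ |Q|<\sigma^{-1}\text{ on }K\cup Y,\qquad |Q|>\sigma^3\text{ off }U\cup V, \]
and $Q'\ne0$ wherever $\sigma^{-1}\le|Q|\le\sigma^3$.

Let $g:=P$ on $U$ and $g:=z_N$ on $V$. Hermite's interpolation polynomial
\[ S(z):=\frac1{2\pi i}\int_{|Q(\zeta)|=\rho}g(\zeta)\,\frac{Q(\zeta)^N-Q(z)^N}{Q(\zeta)^N(\zeta-z)}\,d\zeta \]
has degree less than $qN$, and does not depend on $\rho\in[\sigma,\sigma^3]$. Set $P_N:=S+Q^N$. Taking $\rho=\sigma^3$ and $\rho=\sigma$ respectively, Cauchy's formula gives
\begin{equation}\label{eq:two}
P_N=g+Q^Nu\ \text{ on }\{|Q|\le\sigma^2\},\qquad P_N=Q^Nv\ \text{ on }\{|Q|\ge\sigma^2\},
\end{equation}
where $u$ and $v$ have the form $1-\frac1{2\pi i}\int g(\zeta)Q(\zeta)^{-N}(\zeta-z)^{-1}d\zeta$. Since $z_N\sigma^{-N}\to0$, we have $u\to1$, $u'\to0$ and $v\to1$ uniformly on these sets. This proves (a).

By \eqref{eq:two}, $P_N$ maps $\{|Q|\ge\sigma^2\}$ into itself for large $N$. On this set, $H:=q^{-1}\log|Q|$ satisfies $H\circ P_N=dH+O(1)$, and hence $G=H+O(1/d)$. So $G$ is bounded below there by a positive constant, and all these points escape. On the bounded set $\{|Q|\le\sigma^2\}$, the function $G$ is uniformly bounded by the maximum principle. This proves (b).

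Let $P^{t_i}(b_i)\in\mathcal X$ be the first iterate of $b_i$ outside $K$. By (a) and \eqref{eq:UV}, $P_N^{t_i}$ maps a fixed neighbourhood of $b_i$ into a fixed compact set outside $U\cup V$. This proves (d).

The zeros of $P_N$ lie in $\{|Q|<\sigma^2\}$. By the Gauss--Lucas theorem its critical points lie in a fixed bounded set, so $G$ is uniformly bounded on them. Let $z$ be a critical point. To see that it escapes, we may assume that $|Q(z)|\le\sigma^2$.

Suppose first that $|Q(z)|\ge\sigma^{-1}$. Then
\[ 0=g'(z)+Q(z)^N\bigl(Nu(z)Q'(z)/Q(z)+u'(z)\bigr), \]
so $Q(z)^N=O(1/N)$ and $P_N(z)=g(z)+O(1/N)$. As $z\notin K$, \eqref{eq:UV} shows that $P_N(z)\notin U\cup V$, so $z$ escapes.

On $\{|Q|\le\sigma^{-1}\}$, both $P_N-g$ and its derivative tend to zero uniformly. If $z$ lies in this set and in $V$, then $P_N(z)\in B$, and $z$ escapes. If it lies in this set and in $U$, then it is close to a critical point of $P$. Its orbit follows the orbit of that point until it arrives close to $\mathcal X$ or to $Y$. In the first case it is then outside $U\cup V$, and in the second it is next mapped into $B$. This proves (c).

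Finally, the B\"ottcher map $\varphi$ is conformal on $\{G>\Lambda\}$, with $|\varphi|=e^G$ and $\varphi\circ P_N=\varphi^d$. By (b), the harmonic function $G-\log z_N$ is uniformly bounded on $\{|z-z_N|<z_N/2\}$. So its gradient on $B$ is $O(1/z_N)$, and $\arg\varphi$ varies by $O(e^{-\sqrt N})$ on $B$. For large $N$ this is less than $2\pi/d^k$, which proves (e).
\end{proof}

\begin{cor}[Julia points]\label{cor:julia}
If a domain $D\subset\C$ contains some $b_i$ and a captured point, then $D$ meets $J(P_N)$ for all large $N$.
\end{cor}
\begin{proof}
Let $a\in D$ with $P^j(a)\in\inte Y$. Then $P_N^{j+1}(a)\in B$ for large $N$, so $G(a)/G(b_i)$ is comparable to $N^{t_i-j-1/2}$. This tends to $0$ or $\infty$. If $D$ avoided $J(P_N)$, then $G$ would be positive and harmonic on $D$, and Harnack's inequality would bound the ratio above and below independently of $N$.
\end{proof}

\section{A curve through prescribed points}\label{sec:curve}

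We keep the notation of Proposition~\ref{prop:next}. Let $\mathcal P$ be the union of the orbits of the critical values of $P_N$. It is a closed, discrete, forward-invariant subset of $\C$.

\begin{prop}[Choice of the annulus]\label{prop:curve}
Let $D_1,\dots,D_p$ be neighbourhoods of $b_1,\dots,b_p$, and set $k:=\max t_i+2$. For large $N$ there is a Jordan disc $\Delta_0\subset\C$ with the following properties, where $K_0:=P_N^{-1}(\Delta_0)$.
\begin{enumerate}
\item $\{G\le d^{1/4}\}\subset K_0\subset\inte\Delta_0$.
\item The critical values of $P_N^k$ lie in $\inte\Delta_0$, and $\partial\Delta_0\cap\mathcal P=\emptyset$.
\item $B^*:=P_N^{k-1}(B)$ is a Jordan disc in $\inte\Delta_0\setminus K_0$.
\item The Jordan curve $P_N^{-k}(\partial\Delta_0)$ meets every $D_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Move each $b_i$ slightly, within $D_i$ and within the neighbourhood from Proposition~\ref{prop:next}(d). As only countably many positions need to be avoided, we can arrange that the $P_N$-orbits of the $b_i$ are disjoint from each other and from $\mathcal P$. Set
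\[ w_i:=P_N^k(b_i),\qquad W:=\{P_N^m(w_i)\colon m\ge1,\ 1\le i\le p\}. \]
Let $\Phi$ be the union of $B^*$, the points $w_i$, and the critical values of $P_N^k$.

By Proposition~\ref{prop:next}, $B^*$ is a Jordan disc on which $G=d^{k-1}(\sqrt N+O(1))$. On the orbits of the $b_i$, the values of $G$ lie in $\bigcup_{m\in\Z}d^m[\kappa,\Lambda]$. Since $d=qN$, these orbits avoid $B^*$ when $N$ is large. Hence $W\cap\Phi=\emptyset$.

We construct the complement of $\Delta_0$ by digging channels inward from
\[ E_0:=\{G\ge d^{k+1/4}\}\cup\{\infty\}. \]
This is a Jordan disc with $P_N(E_0)\subset\inte E_0$. It avoids $\Phi$, on which $G\le\Lambda d^k$. Its interior contains $P_N(B^*)$, and contains $P_N^m(w_i)$ whenever $m\ge t_i+1$.

Suppose that $E_j\supset E_0$ is a Jordan disc that avoids $\Phi$ and satisfies $P_N(E_j)\subset\inte E_j$. Since $E_j$ contains no finite critical value,
\[ \Omega_j:=P_N^{-1}(\inte E_j) \]
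is a Jordan domain. It contains $E_j$ and $B^*$, and the set $W\setminus E_j$ is finite. So there is a Jordan disc $E_{j+1}\subset\Omega_j$ that avoids $\Phi$ and contains $E_j\cup(W\cap\Omega_j)$ in its interior. Then
\[ P_N(E_{j+1})\subset\inte E_j\subset\inte E_{j+1}, \]
so the construction can continue.

By induction, $P_N^m(w_i)\in\inte E_j$ whenever $m\ge\max(1,t_i+1-j)$. Hence, for $s:=\max t_i$, we have $W\subset\inte E_s$ and $w_i\in\Omega_s\setminus E_s$. In one last step, choose a Jordan disc $E\subset\Omega_s$ with $E_s\subset\inte E$ that has all the $w_i$ on its boundary and avoids both $B^*$ and the finite set $\mathcal P\setminus E_s$. Again $P_N(E)\subset\inte E$.

Set $\Delta_0:=\Ch\setminus\inte E$. Then $K_0\subset\inte\Delta_0$, and (b), (c) and (d) hold by construction. Moreover, $E\subset P_N^{-(s+1)}(E_0)$, so $G\ge d^{5/4}$ on $E$. Hence $G>d^{1/4}$ outside $K_0$, which proves (a).
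\end{proof}

\section{Rings and spirals}\label{sec:pattern}

In this section, fix $N$ and write $P$ for $P_N$. Let $k$, $\Delta_0$, $K_0$ and $B^*$ be as in Proposition~\ref{prop:curve}, and let $\eps>\diam(\Ch\setminus K_0)$. Fix $\ell\ge k$ so that all components of $P^{-\ell}(\Delta_0)$ have diameter less than $\eps$. This holds for all large $\ell$, since $J(P)$ is totally disconnected.

Let $A:=\Delta_0\setminus\inte K_0$. The set $\mathcal P$ avoids $\partial A$ and meets $A$ in a finite set. Choose a Jordan disc $Z\subset\inte A$ that contains $B^*$ and $\mathcal P\cap A$.

A \emph{ring} is a Jordan curve in $A\setminus Z$ that is essential in $A$. We write $\gamma<\gamma'$ if $\gamma'$ surrounds $\gamma$. A \emph{lift} of a connected set is a component of its preimage under $P^j$, where $0\le j\le\ell$ is the \emph{order} of the lift. If $\gamma<\gamma'$, then each lift of $\gamma$ is surrounded by exactly one lift of $\gamma'$ of the same order. We call these two lifts \emph{adjacent}.

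A \emph{collar} of a ring $\gamma$ is a closed annulus $T$ that avoids $Z\cup\mathcal P$ and has $\gamma$ as a boundary curve. We require it to be parametrised by $(\R/\Z)\times[0,1]$ so that all lifts of the \emph{fibres} $\{\theta\}\times[0,1]$ have diameter less than $\eps$. Every ring has arbitrarily narrow collars on either side.

A \emph{spiral} in $T$ is an arc that winds around $T$ more than $d^\ell$ times. The lifts of $T$ are annuli that cover $T$ with degree at most $d^\ell$. So a lifted spiral meets every fibre of the lifted collar that contains it, and passes within $\eps$ of every point of that collar.

\begin{lem}[A slowly varying chain]\label{lem:chain}
There are rings
\[ \partial K_0=\gamma_0<\gamma_1<\dots<\gamma_r=\partial\Delta_0, \]
and arcs $\alpha_i\subset A\setminus Z$ crossing the annulus between $\gamma_{i-1}$ and $\gamma_i$, with the following properties. Adjacent lifts of $\gamma_{i-1}$ and $\gamma_i$ have Hausdorff distance at most $\eps$, and all lifts of $\alpha_i$ have diameter less than $\eps$.
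\end{lem}
\begin{proof}
The only difficulty is to pass over $Z$, whose lifts may be large and may contain critical points.

Let $T_-$ be an outer collar of $\partial K_0$, disjoint from $\partial\Delta_0$. By pushing a narrow finger inward from $\partial\Delta_0$, we find a ring $\beta_+<\partial\Delta_0$ that surrounds $K_0\cup Z$ and contains a spiral in $\inte T_-$. Let $T_+$ be an inner collar of $\beta_+$, disjoint from $\partial K_0$. Starting on $\partial K_0$, follow a fibre of $T_-$ until it first reaches $T_+$, and continue along a spiral in $T_+$. Pushing a narrow finger along this arc gives a ring $\beta_-\subset T_-\cup T_+$ with $\partial K_0<\beta_-<\beta_+$. It contains a spiral in $T_+$ and does not surround $Z$.

Let $\tilde\beta_-$ and $\tilde\beta_+$ be adjacent lifts of these rings. In the following, all lifts have the same order as these two. The curve $\tilde\beta_-$ contains a lifted spiral in the inner collar of $\tilde\beta_+$, so it passes within $\eps$ of every point of $\tilde\beta_+$.

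Conversely, let $x\in\tilde\beta_-$. If $x$ lies over $T_+$, then it is within $\eps$ of $\tilde\beta_+$. Otherwise, $x$ lies in a lift $\tilde T_-$ of $T_-$. There are no points of $\mathcal P$ between $\beta_+$ and $\partial\Delta_0$, so the lift of $\partial\Delta_0$ that surrounds $x$ surrounds only one lift of $\beta_+$, namely $\tilde\beta_+$. Hence $\tilde\beta_+$ contains a lifted spiral in $\tilde T_-$, and again passes within $\eps$ of $x$. For the arc between $\beta_-$ and $\beta_+$, take a suitable piece of a fibre of $T_+$.

The closed annulus between $\partial K_0$ and $\beta_-$ avoids $Z\cup\mathcal P$, as does that between $\beta_+$ and $\partial\Delta_0$. By uniform continuity, each can be cut into finitely many collars. Their boundary curves and fibres complete the chain.
\end{proof}

\subsection*{The cores}
Choose pairwise disjoint outer collars $T_i$ of the rings $\gamma_i$, with $T_0=P^{-1}(T_r)$. For $1\le i\le r$, let $\Psi_i$ be the image of the pseudo-circle under a homeomorphism $\A\to\inte T_i$, and set $\Psi_0:=P^{-1}(\Psi_r)$. We call the lifts of the $\Psi_i$ \emph{cores}.

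By Lemma~\ref{lem:cover}, each core is hereditarily indecomposable and is the boundary of both of its sides. It meets every fibre of its lifted collar, so it has Hausdorff distance at most $\eps$ from the corresponding lifted ring. If a lift of $\Psi_i$ surrounds a lift of $\Psi_{i-1}$ of the same order, we call them \emph{parent} and \emph{child}. Their Hausdorff distance is at most $3\eps$.

The critical values of $P^{k-1}$ lie in $\inte K_0$, so $P^{-j}(\Psi_i)$ is connected for $j\le k-1$. We call
\[ \Psi^*:=P^{-(k-1)}(\Psi_0)=P^{-k}(\Psi_r) \]
the \emph{central core}. The cores outside $\Psi^*$ are linearly nested, and each has exactly one child.

\subsection*{The tails}
Let $R_i$ be the open annulus between $\Psi_{i-1}$ and $\Psi_i$. Choose a properly embedded line
\[ \lambda_i\subset R_i\cap(T_{i-1}\cup\alpha_i\cup T_i) \]
whose two ends spiral towards $\Psi_{i-1}$ and $\Psi_i$ respectively. We do this so slowly that each end of each lift of $\lambda_i$ accumulates on an entire core. To achieve this, take a nested sequence of essential Jordan curves converging to $\Psi_i$ from inside, and let $\lambda_i$ make more than $d^\ell$ turns sufficiently close to each of them. The lifts of these curves converge to the cores, because a core is the boundary of each of its sides. The other end is treated in the same way.

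Thicken $\lambda_i$ to a properly embedded strip $e_i\colon\R\times[0,1]\to R_i$ that avoids $Z\cup\mathcal P$. Make it so narrow that the lifts of the cross-sections $e_i(\{s\}\times[0,1])$ have diameter less than $\eps$, and that these diameters tend to zero as $|s|\to\infty$. Set $\Sigma_i:=e_i(\hat\Psi)$.

A \emph{tail} is a copy of $\Sigma_i$ in a lift of this strip. Its points inherit the parameter $s$. Each tail joins a child to its parent, and every child is joined to its parent by at least one tail. Every point of a tail is within $3\eps$ of one of its two cores, so
\begin{equation}\label{eq:tail}
\text{a tail lies in the closed $6\eps$-neighbourhood of each of its two cores.}
\end{equation}

\subsection*{The pattern}
Define
\[ O:=\bigcup_{i=1}^r(R_i\setminus\Sigma_i),\qquad \M:=\Ch\setminus\bigcup_{j=0}^{\ell}P^{-j}(O). \]
Then $O$ is open and contains $Z$. The compact set $\M$ is the union of finitely many cores, tails and \emph{caps}. The caps are the union of $\Psi_r$ with its outside, and the components of $P^{-\ell}(\Fill\Psi_0)$. Each cap is bounded by a core and has diameter less than $\eps$.

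By Theorem~\ref{thm:pc}(b), the union of a tail and its two cores is connected. So $\M$ is a continuum. For the same reason $\Ch\setminus O$ is connected, and hence all components of $O$ are simply connected.

\begin{lem}[The pattern is crooked]\label{lem:crooked}
If every point of $\M$ is within $3\eps$ of $\Psi^*$, then $\M$ is $6\eps$-crooked.
\end{lem}
\begin{proof}
By a \emph{node} we mean a cap, or a core that is not part of a cap. The nodes and tails partition $\M$, and each tail is relatively open in $\M$. Each node has a core, namely itself or its boundary.

\smallskip\noindent\emph{Claim.} A continuum $C\subset\M$ that meets a node, and is not contained in it, contains the core of that node.

Parametrise the tails that end at the node so that $s\to+\infty$ there. Suppose that, on each of them, $C$ omits arbitrarily large values of $s$. Cut each tail at such a value. The node together with the remaining ends of the tails meets $C$ in a relatively open and closed set, and hence contains $C$. Letting the cuts tend to infinity, we see that $C$ lies in the node, a contradiction. So on some tail, $C$ attains all large values of $s$. The cross-sections shrink and the lifted line accumulates on the whole core, so $C$ contains the core. This proves the claim.

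\smallskip
Now let $C_0,C_1\subset\M$ be intersecting continua, and set $C:=C_0\cup C_1$. If $C$ lies in a cap, then $\diam C<\eps$. If $C$ lies in a core or a tail, then $C_0$ and $C_1$ are nested, by Lemma~\ref{lem:cover} or Theorem~\ref{thm:pc}(b).

So we may assume that $C$ meets a node and is not contained in any. For each node that $C$ meets, one of $C_0$ and $C_1$ meets it without being contained in it, and hence contains its core. It therefore suffices to find a node met by $C$ whose core $\Theta$ passes within $6\eps$ of every point of $C$.

If $C$ meets $\Psi^*$, take $\Theta=\Psi^*$. Suppose next that $C$ lies inside $\Psi^*$. Among the cores of the nodes met by $C$, choose $\Theta$ to be one that is not surrounded by another. Then $C$ avoids the parent of $\Theta$. Being connected, $C$ lies in the union of $\Fill\Theta$ and the tails from $\Theta$ to its parent.

Suppose finally that $C$ lies outside $\Psi^*$, and let $\Theta$ be the innermost core of a node met by $C$. Then $C$ avoids the unique child of $\Theta$. So $C$ lies in the union of $\Theta$, its outside, and the tails from $\Theta$ to its child.

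In both cases, points of $C$ on these tails are within $6\eps$ of $\Theta$, by \eqref{eq:tail}. Any other point $x\in C$ lies on $\Theta$, or is separated from $\Psi^*$ by $\Theta$. So a shortest arc from $x$ to $\Psi^*$ meets $\Theta$, and $x$ is within $3\eps$ of $\Theta$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

The preceding sections combine to give the following inductive step.

\begin{prop}[Creating crookedness at a prescribed scale]\label{prop:step}
Let $(P,\Delta,Y)$ be a model, and let $\eps,\eta,R>0$. Let $\mathcal D$ be a finite collection of open spherical discs, each containing a free point and a captured point. Then there are a model $(\tilde P,\tilde\Delta,\tilde Y)$ and a continuum $X\subset\Ch$ containing $\infty$ such that:
\begin{enumerate}
\item $|\tilde P-P|<\eta$ on $K$.
\item For some $k\geq 1$, we have $\tilde P^k(Y)\subset\inte\tilde Y$, and $|\tilde P^j|>R$ on $Y$ for $1\le j\le k$.
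\item $J(\tilde P)$ meets every disc in $\mathcal D$.
\item $X$ is $12\eps$-crooked, and every point in the closure of $\Ch\setminus X$ is captured by the new model.
\item Every point of $X$ is at distance less than $5\eps$ from a free point and from a captured point of the new model.
\item There is $\rho>R$ with $K\subset\{|z|\le\rho\}\subset\tilde K:=\tilde P^{-1}(\tilde\Delta)$ and $\log M(\rho,\tilde P)<(\log\rho)^6$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:growth}, using Proposition~\ref{prop:step}]
We construct models $(P_n,\Delta_n,Y_n)$, continua $X_n$, collections $\mathcal D_n$ and numbers $\eta_n>0$; from here on, subscripts refer to this induction. Begin with $P_0(z)=z^2-10$, $\Delta_0=\{|z|\le20\}$, $Y_0=\{|z-15|\le1\}$, $\mathcal D_0=\emptyset$ and $\eta_0=1$.

For $n\ge1$, apply Proposition~\ref{prop:step} to the previous model, with
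\[ \mathcal D=\mathcal D_{n-1},\qquad \eps=1/n,\qquad R=n,\qquad \eta=2^{-n}\min_{m<n}\eta_m. \]
This gives $(P_n,\Delta_n,Y_n)$, $X_n$, $k_n$ and $\rho_n$. Let $\mathcal D_n$ be a finite cover of $X_n$ by discs of radius $5/n$ centred on $X_n$. By (e), each contains a free point and a captured point.

The following statements hold for $g=P_n$.
\begin{itemize}
\item[(i)] $g^{k_n}(Y_{n-1})\subset\inte Y_n$, and $|g^j|>n$ on $Y_{n-1}$ for $1\le j\le k_n$.
\item[(ii)] The orbit of every point in the closure of $\Ch\setminus X_n$ meets $\inte Y_n$.
\item[(iii)] Every disc in $\mathcal D_{n-1}$ contains a repelling periodic point of $g$.
\item[(iv)] $\log M(\rho_n,g)<(\log\rho_n)^6$.
\end{itemize}
By compactness, (i) and (ii) involve only finitely many iterates, and the orbits concerned stay in $\inte K_n$ until they reach $Y_n$. The cycles in (iii) also lie in $\inte K_n$. So we can choose $\eta_n$ such that (i)--(iv) hold for every entire function $g$ with $|g-P_n|\le\eta_n$ on $K_n$. This completes the induction.

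By (f), the sets $K_n$ increase and exhaust $\C$. Hence $P_n$ converges locally uniformly to an entire function $f$, with $|f-P_n|\le\eta_n$ on $K_n$. So $f$ satisfies (i)--(iv) for all $n$. Since $\infty\in X_n$, (iii) shows that the repelling periodic points of $f$ form an unbounded set. Thus $f$ is transcendental.

By (i), the iterates of $f$ tend to infinity uniformly on each $Y_n$. By (ii), every point outside $X_n$ therefore lies in the Fatou set and escapes. So $\hat J(f)\subset X_n$. By (iii), every point of $X_n$ is within $10/n$ of $J(f)$. Hence $X_n\to\hat J(f)$ in the Hausdorff metric, and $\hat J(f)$ is a continuum. It is $12/n$-crooked for every $n$, so it is hereditarily indecomposable.

Every point of the Fatou set lies outside some $X_n$, and hence escapes. The growth estimate is (iv).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Choose finitely many open spherical discs $D$ of radius $\eps$ such that the concentric closed discs $D'$ of radius $\eps/2$ cover $\Ch$. Call such a disc \emph{active} if it contains a free point. Discs containing $\infty$ are active. By Lemma~\ref{lem:dich}, each inactive disc satisfies $P^{j(D)}(D)\subset\inte Y$ for some $j(D)\ge0$.

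Pick a free point in each active disc and in each disc of $\mathcal D$. Apply Propositions~\ref{prop:next} and~\ref{prop:curve} to these points, obtaining $k$, and set $\tilde P:=P_N$. We take $N$ so large that the following hold.
\begin{itemize}
\item Properties (a) and (c) hold, by Proposition~\ref{prop:next}(a) and Corollary~\ref{cor:julia}.
\item $\tilde P(Y)\subset B$, and $|\tilde P^j|>R$ on $B$ for all $j\ge0$. This uses Proposition~\ref{prop:next}(b).
\item $\tilde P^{j(D)}(D')\subset\inte Y$ for every inactive disc $D$.
\item $\diam(\Ch\setminus K_0)<\eps$, by Proposition~\ref{prop:curve}(a).
\item The number $\rho:=\exp(d^{1/4}-\Lambda)$ exceeds $R$, and satisfies $K\subset\{|z|\le\rho\}$ and $d^{5/4}+\Lambda<(\log\rho)^6$.
\end{itemize}
On $\{|z|\le\rho\}$ we have $G\le d^{1/4}$. So this disc lies in $K_0$, and $\log M(\rho,\tilde P)\le d^{5/4}+\Lambda$.

Now carry out the construction of Section~\ref{sec:pattern} for $\tilde P$, with $\ell\ge j(D)+k$ for all inactive $D$. For such a disc,
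\[ \tilde P^{j(D)+k}(D')\subset B^*\subset O, \]
so $D'$ is disjoint from $\M$. Hence every point of $\M$ lies in an active disc. It is thus within $2\eps$ of the curve $\tilde P^{-k}(\partial\Delta_0)$, and within $3\eps$ of $\Psi^*$. By Lemma~\ref{lem:crooked}, $\M$ is $6\eps$-crooked.

Let $X$ be the closed $\delta$-neighbourhood of $\M$, where $\delta<\eps$ is small. This is a continuum containing $\infty$, and it is $12\eps$-crooked by Lemma~\ref{lem:stable}. Since $\Psi_r\subset\overline O$, the core $\Psi^*$ lies in the closure of $\Ch\setminus\M$. So we may also assume that every point of $\Psi^*$ is at distance less than $\eps$ from $\Ch\setminus X$.

The closure of $\Ch\setminus X$ is a compact subset of the disjoint union of the open sets $\tilde P^{-j}(O)$, $0\le j\le\ell$. Mapping each part forward to $O$ and adding $B^*$, we obtain a compact subset of $O$. The components of $O$ are simply connected, so this compact set lies in the interior of a finite union $\tilde Y\subset O$ of disjoint Jordan discs.

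The set $\tilde P^{-1}(\Fill\Psi_r)=\Fill\Psi_0$ is disjoint from $\tilde Y$ and is surrounded by $\Psi_r$. Choose a Jordan disc $\tilde\Delta$ that contains $\Fill\Psi_r$ in its interior, and is so close to it that $\tilde K$ is also disjoint from $\tilde Y$ and surrounded by $\Psi_r$. Then $(\tilde P,\tilde\Delta,\tilde Y)$ is a model, and $\tilde K\supset K_0$. Properties (b), (d) and (f) hold by construction.

Points of $\Psi^*$ are free for the new model, since their orbits run through cores to $\Psi_r$ and then stay outside $\Fill\Psi_r$. Every point of $X$ is within $4\eps$ of $\Psi^*$, so (e) follows from the choice of $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nested}]
A non-degenerate indecomposable continuum has uncountably many pairwise disjoint composants, each connected and dense \cite[Chapter~XI]{Na}. One composant of $\hat J(f)$ omits $\infty$, so $J(f)$ is connected. It contains no arc, since arcs are decomposable. Finally, adding $\infty$ to two unbounded closed connected subsets of $J(f)$ gives two intersecting subcontinua of $\hat J(f)$, which must be nested.
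\end{proof}

\end{document}
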